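# The hydrodynamic limit of the three-dimensional Vlasov–Navier–Stokes system for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, as the particle relaxation time tends to zero, Leray solutions of the Vlasov–Navier–Stokes system on $\mathbb T^3$ converge globally in time, up to extraction, to Leray solutions of the inhomogeneous incompressible Navier–Stokes equations. The data need not be small, smooth or well prepared, and there is no diffusion in velocity. The light particle regimes are included. With a rapidly mixing random force on the particles, the limit is the stochastic inhomogeneous Navier–Stokes system.

## 1. Introduction

### 1.1. The problem

A thin spray is described by a particle distribution $f(t,x,v)\ge0$ and a fluid velocity $u(t,x)$, with $x\in\mathbb T^3=\mathbb R^3/\mathbb Z^3$ and $v\in\mathbb R^3$:

$$
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\frac1\varepsilon\operatorname{div}_v[(u-v)f]=0,\\
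&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=\frac{\kappa_\varepsilon}{\varepsilon}(j-\rho u),\qquad \operatorname{div}u=0 .
\end{aligned}\tag{1}
$$

Here $(\rho,j,\Pi)=\int(1,v,v\otimes v)f\,dv$. The parameter $\varepsilon\to0$ is the relaxation time, and $\kappa_\varepsilon\in[\varepsilon,1]$ is the mass ratio of the two phases. We assume $\kappa_\varepsilon\to\kappa$. The *fine particle regime* is $\kappa_\varepsilon=1$, and the *light particle regime* is $\kappa_\varepsilon=\varepsilon$. The formal limit is

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=0,\\
&\partial_t[(1+\kappa\rho)u]+\operatorname{div}[(1+\kappa\rho)u\otimes u]-\Delta u+\nabla p=0 .
\end{aligned}\tag{2}
$$

The energy and dissipation of (1) are

$$
\mathcal E=\frac12\int|u|^2+\frac{\kappa_\varepsilon}2\iint|v|^2f,\qquad
\mathcal D=\int|\nabla u|^2+\frac{\kappa_\varepsilon}{\varepsilon}\iint|v-u|^2f .
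$$

Let $L^2_\sigma$ be the space of divergence-free $L^2$ fields, and $\mathbb P$ the orthogonal projector onto it. A *Leray solution* of (1) is a distributional solution with $u\in C_w([0,\infty);L^2_\sigma)\cap L^2_{\rm loc}H^1$ and $f\in L^\infty_{\rm loc}([0,\infty);L^1\cap L^\infty)$, such that $\mathcal E(t)+\int_0^t\mathcal D\le\mathcal E(0)$ for all $t$. Such solutions were constructed in [1].

### 1.2. Known results

When Fokker–Planck diffusion is added to (1), an entropy estimate controls the density. In that setting the limits were studied by Goudon, Jabin and Vasseur [2], with a smooth limit solution in the fine regime. See [3, 4] for recent results on strong solutions.

Without diffusion, the energy bounds $\rho$ uniformly only in $L^1$, and inertial particles tend to cluster. Several works treat reduced models: a smoothed fluid velocity [5], one space dimension [6], or steady Stokes flow [7]. Debussche, Rosello and Vovelle [8] treat a randomly forced one-dimensional model, in which the fluid solves a heat equation and does not feel the particles in the limit.

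The best result I know for (1) is that of Han-Kwan and Michel [9]. They assume that $u_0$ is bounded in $H^1$ and in suitable Besov spaces. They prove convergence for short times, and for all times under additional smallness assumptions. In the fine regime, even for short times, they also require that $\|f_0\|_{L^1_vL^\infty_x}$ be small and that $\iint|v-u_0|^pf_0\lesssim\varepsilon^{p-1}$ for some $p>3$.

### 1.3. New results

We assume only that, for some arbitrarily large constant $A$,

$$
\mathcal E^\varepsilon(0)\le A,\quad f_0^\varepsilon\le e^{A/\varepsilon},\quad f^\varepsilon_0(x,v)\le g_\varepsilon(v-w_\varepsilon(x)),\quad \|g_\varepsilon\|_{L^1}\le A,\quad \operatorname{Lip}w_\varepsilon\le A. \tag{H}
$$

For fixed data it suffices that $u_0\in L^2_\sigma$, $f_0\in L^\infty\cap L^1_vL^\infty_x$ and $|v|^2f_0\in L^1$. After rescaling $v$, (H) also covers the "light and fast" regimes of [9].

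After extraction, $u_0^\varepsilon$, $\rho_0^\varepsilon$ and $\kappa_\varepsilon j_0^\varepsilon$ converge weakly in $L^2$. Call the limits $u_0$, $\rho_0$ and $J_0$. Let $u_{\rm in}\in L^2_\sigma$ be the unique solution of

$$\mathbb P[(1+\kappa\rho_0)u_{\rm in}]=\mathbb P[u_0+J_0].$$

**Theorem 1.** *Let $(f^\varepsilon,u^\varepsilon)$ be any Leray solutions of (1) whose data satisfy (H). Along a subsequence,*

- *$u^\varepsilon\to u$ strongly in $L^2((0,T)\times\mathbb T^3)$ for every $T<\infty$;*
- *$\rho^\varepsilon(t)\rightharpoonup\rho(t)$ weakly in $L^1$ for every $t\ge0$;*
- *if $\kappa>0$, then $f^\varepsilon\to\rho\,\delta_{v=u}$ in distributions.*

*The pair $(\rho,u)$ is a global weak solution of (2) with data $(\rho_0,u_{\rm in})$. The density $\rho$ is bounded, and for almost every $t$*

$$\frac12\int(1+\kappa\rho)|u|^2(t)+\int_0^t\!\!\int|\nabla u|^2\le\liminf\mathcal E^\varepsilon(0).\tag{3}$$

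*If the data do not depend on $\varepsilon$, the right side can be replaced by $\frac12\int(1+\kappa\rho_0)|u_{\rm in}|^2$, so that $(\rho,u)$ is a Leray solution of (2).*

The two-dimensional case follows by multiplying $f$ by $e^{t/\varepsilon}\phi(e^{t/\varepsilon}v_3)$, where $\phi$ is an even, bounded, compactly supported probability density.

The first ingredient is an estimate for the linear Vlasov equation. It replaces the usual Lipschitz bound on $u$ by the energy bound.

**Theorem 2.** *Let $T\le\infty$ and $u\in L^\infty(0,T;L^2)$, with $\nabla u\in L^2(0,T;L^2)$ and $\int_0^T\|\operatorname{div}u\|_\infty\le1$. Let $f$ solve the first equation of (1) with bounded datum $0\le f_0\le g(v-w(x))$, where $g\in L^1$ and $\varepsilon\operatorname{Lip}w\le\frac18$. Then $f=f^\flat+f^\sharp$, where $f^\flat,f^\sharp\ge0$ solve the same equation and, for all $t<T$,*

$$\|\rho^\flat(t)\|_\infty\le e^3\|g\|_{1},\qquad \iint f^\sharp(t)\le C\varepsilon\|g\|_1\int_0^T\|\nabla u\|_2^2 .$$

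*The constant $C$ is universal.*

The exceptional particles $f^\sharp$ have mass $O(\varepsilon)$. In the fine regime this is critical: the energy bound still allows them to move at speed $\varepsilon^{-1/2}$ and to exert a force of order one. The second ingredient, Proposition 4, shows that this force tends to zero.

The same proof gives a diffusion approximation with full two-way coupling. Let $(m_t)$ be a centred, stationary, càdlàg Markov process with values in a bounded subset of $H^3(\mathbb T^3;\mathbb R^3)$. We assume it is mixing in the sense of [8]: from every initial state it can be coupled to the stationary process with mean distance at time $t$ bounded by a fixed nonincreasing integrable function of $t$.

Take $\kappa_\varepsilon=1$ and $b^\varepsilon(t)=\varepsilon^{-1/2}m_{t/\varepsilon}$. Add $b^\varepsilon\cdot\nabla_vf$ to the left side of the Vlasov equation, and the work $\int_0^t\!\int j\cdot b^\varepsilon$ to the right side of the energy inequality. Put $B^\varepsilon(t)=\int_0^tb^\varepsilon$.

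**Theorem 3.** *Let $(f^\varepsilon,u^\varepsilon)$ be random Leray solutions of this forced system, with deterministic data as above, adapted to a filtration for which $m_{t/\varepsilon}$ is Markov. Along any sequence $\varepsilon\to0$, the laws of $(\rho^\varepsilon,u^\varepsilon,B^\varepsilon)$ are tight in*

$$C([0,T];H^{-2})\times L^2((0,T)\times\mathbb T^3)\times C([0,T];H^3).$$

*Every limit is a martingale weak solution, with data $(\rho_0,u_{\rm in})$, of $\partial_t\rho+\operatorname{div}(\rho u)=0$, $\operatorname{div}u=0$ and*

$$d[(1+\rho)u]+\big(\operatorname{div}[(1+\rho)u\otimes u]-\Delta u+\nabla p\big)dt=\rho\,dB .$$

*Here $B$ is a Wiener process with covariance kernel $\int_{\mathbb R}\mathbb E[m_0(x)\otimes m_t(y)]\,dt$.*

The noise is scaled differently from [8], so that it injects energy of order one when the particles carry a finite fraction of the mass. Theorem 3 takes the adapted solutions as given.

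### 1.4. Two standard tools

For $u\in L^\infty L^2\cap L^2H^1\subset L^3_{t,x}$, the field $c=(v,(u-v)/\varepsilon)$ lies in $L^1_tW^{1,1}_{\rm loc}$, has constant divergence, and satisfies $|c|/(1+|v|)\in L^1_t(L^1+L^\infty)$. By DiPerna–Lions [10], the Vlasov equation has a unique solution in $L^\infty_{\rm loc}(L^1\cap L^\infty)$. It is continuous in $L^1$, satisfies $\|f(t)\|_\infty\le e^{3t/\varepsilon}\|f_0\|_\infty$, and is the push-forward of $f_0$ by the flow $(X,V)(t,z)$ of $c$, where $z=(x,v)$.

Let $\mathfrak m(t,\cdot)$ be a large constant multiple of the Hardy–Littlewood maximal function of $|\nabla u(t)|$. Then

$$|\nabla u|\le\mathfrak m,\qquad |u(x)-u(y)|\le(\mathfrak m(x)+\mathfrak m(y))|x-y|,\qquad\|\mathfrak m\|_2\le C\|\nabla u\|_2. \tag{4}$$

The pointwise bounds hold outside a null set, and everywhere if $u$ is smooth in $x$.

## 2. Proof of Theorem 2

We use maximal functions along trajectories, as in Crippa–De Lellis [11], and slice $f_0$ into monokinetic sheets, as in the multiphasic viewpoint [12]. The Jacobian computation is a rigorous form of Maxey's formula [13] for the compressibility of the particle flow.

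First assume that $u\in L^2_{\rm loc}C^2_x$. Define

$$\tau(z)=\inf\Big\{t<T:\ \varepsilon\int_0^t\mathfrak m(s,X(s,z))^2ds\ge\tfrac1{64}\Big\},$$

with $\tau=T$ if the set is empty. Fix $\xi\in\mathbb R^3$ and $t<T$. Consider the Lipschitz map $\Phi(x)=X(t,x,w(x)+\xi)$ on the set $E=\{x:\tau(x,w(x)+\xi)>t\}$.

We use the following elementary fact. Suppose that $y\ge0$ satisfies

$$\varepsilon y'\le-y+\varepsilon y^2+\mathfrak a,\qquad\varepsilon y(0)\le\tfrac18,\qquad\varepsilon^{1/2}\|\mathfrak a\|_{L^2}\le\tfrac14 .\tag{5}$$

As long as $\varepsilon y\le\frac12$, we have

$$y(s)\le y(0)e^{-s/2\varepsilon}+\varepsilon^{-1}\int_0^se^{-(s-r)/2\varepsilon}\mathfrak a(r)\,dr.$$

Cauchy–Schwarz, continuity and Young's inequality therefore give

$$\varepsilon y\le\tfrac38,\qquad \varepsilon^{1/2}\|y\|_{L^2}\le\tfrac18+2\varepsilon^{1/2}\|\mathfrak a\|_{L^2}.\tag{6}$$

*Injectivity.* Take two distinct points of $E$, and let $X_1,X_2$ be any lifts of their trajectories to $\mathbb R^3$. By (4), $Y=X_1-X_2$ satisfies $|\varepsilon Y''+Y'|\le\mathfrak a|Y|$, with $\mathfrak a=\mathfrak m(X_1)+\mathfrak m(X_2)$. While $Y\ne0$, the ratio $y=|Y'|/|Y|$ satisfies (5). It is therefore bounded, so $Y$ cannot vanish on $[0,t]$. Hence $\Phi:E\to\mathbb T^3$ is injective.

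*Jacobian.* For almost every $x\in E$, the matrix $J=\nabla_x[X(\cdot,x,w(x)+\xi)]$ solves $\varepsilon J''+J'=\nabla u(X)J$. Thus $R=J'J^{-1}$ solves

$$\varepsilon R'+\varepsilon R^2+R=\nabla u(X),\qquad R(0)=\nabla w(x).$$

Its operator norm satisfies (5) with $\mathfrak a=\mathfrak m(X)$ and $\varepsilon^{1/2}\|\mathfrak a\|_{L^2}\le\frac18$. In particular $J$ stays invertible. Taking traces and using (6),

$$|\log\det J(t)|=\Big|\int_0^t\operatorname{div}u(X)-\varepsilon[\operatorname{tr}R]_0^t-\varepsilon\int_0^t\operatorname{tr}R^2\Big|\le1+\tfrac32+\tfrac{27}{64}<3 .$$

By the area formula and integration in $\xi$, every measurable $\phi\ge0$ satisfies

$$\int\phi(X(t,z))\mathbf 1_{\tau(z)>t}f_0(z)\,dz\le e^3\|g\|_1\int\phi\,dx .\tag{7}$$

Set $f_0^\flat=\mathbf 1_{\tau=T}f_0$. Then (7) gives the bound on $\rho^\flat$. Taking $\phi=\mathfrak m(t,\cdot)^2$ in (7) and integrating in time gives

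$$\frac1{64\varepsilon}\int_{\tau<T}f_0\le e^3\|g\|_1\int_0^T\|\mathfrak m\|_2^2 ,$$

which is the bound on $f^\sharp$.

For general $u$, apply this to spatial mollifications $u_n$. The solutions $f_n^\flat$ are bounded in $L^1\cap L^\infty$, locally in time, and $u_n\to u$ in $L^2_{\rm loc}$. A weak-$*$ limit $f^\flat$ solves the Vlasov equation with field $u$ and a datum $0\le f_0^\flat\le f_0$. Both bounds pass to the limit, the second being a statement about $f_0-f_0^\flat$. By uniqueness, $f^\sharp=f-f^\flat\ge0$. ∎

## 3. The exceptional particles exert no force

In this section and in §4.1 we fix $T<\infty$ and take $\varepsilon$ small. We allow an extra acceleration $b^\varepsilon(t,x)$ in the Vlasov equation, with $b^\varepsilon=0$ for Theorem 1. We assume (H) and

$$\sup_{[0,T]}\mathcal E+\int_0^T\mathcal D\le C,\qquad\|b^\varepsilon\|_{L^\infty W^{1,\infty}}\le C\varepsilon^{-1/2}.\tag{8}$$

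Constants never depend on $\varepsilon$, and we often omit the superscript $\varepsilon$. Theorem 2, applied to $u+\varepsilon b$, gives $\rho^\flat\le C$ and $\iint f^\sharp\le C\varepsilon$. Split the force on the fluid accordingly into $F^\flat+F^\sharp$. By Cauchy–Schwarz,

$$\|F^\flat\|_{L^2L^2}\le C\varepsilon^{-1/2},\qquad\|F^\sharp\|_{L^2L^1}\le C\kappa_\varepsilon^{1/2}.$$

**Proposition 4.** *$F^\sharp\to0$ in $\mathcal D'((0,T)\times\mathbb T^3)$.*

This is immediate when $\kappa=0$. In general the argument runs as follows. Slow exceptional particles carry too little momentum flux to matter. For the others we descend through dyadic boxes, and stop when a box is dense and has small mean force. Inside such a box the rescaled velocities nearly agree, so its contribution is small. Before stopping, the fluid equation gives a square-function bound on the force. We pair this bound with a cutoff of the fast region that is small in $H^1$.

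### 3.1. Reduction

Put $\mu=\kappa_\varepsilon\varepsilon^{-1}f_0^\sharp\,dz$, and let $\nu=dt\otimes\mu$ on $\Omega=(0,T)\times\mathbb T^3\times\mathbb R^3$. Write $|\mu|,|\nu|$ for total masses and $\|\cdot\|$ for the norm of $L^2(\nu)$. Set

$$a=V-u(t,X),\qquad W=\varepsilon^{1/2}V.$$

Then

$$|\mu|+\|a\|+\|W\|\le C,\qquad \dot X=\varepsilon^{-1/2}W,\qquad\dot W=-\varepsilon^{-1/2}a+O(1),\tag{9}$$

and $\langle F^\sharp,\varphi\rangle=\int a\cdot\varphi(t,X)\,d\nu$. Since $u$ is bounded in $L^{10/3}_{t,x}$, the fluid equation reads

$$\partial_tu-\Delta u+\nabla p=F^\sharp+G,\qquad G=F^\flat-u\cdot\nabla u,\qquad\|G\|_{L^{5/4}_{t,x}}\le C\varepsilon^{-1/2}.\tag{10}$$

Fix a vector field $\varphi\in C_c^\infty((0,T)\times\mathbb T^3)$ and $\delta\in(0,1)$. Let $\Gamma\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ be the identity near $0$, with $|\Gamma|\le\delta$. Integrating $\varepsilon^{1/2}\frac d{dt}[\varphi(t,X)\cdot\Gamma(W)]$ and using (9) gives

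$$\limsup_{\varepsilon\to0}\Big|\int\varphi(t,X)\cdot\nabla\Gamma(W)a\,d\nu\Big|\le C\delta .$$

The entries of $\mathrm{Id}-\nabla\Gamma$ are bounded, Lipschitz, and vanish at $0$. So it suffices to prove the following for each bounded Lipschitz function $\chi$ with $\chi(0)=0$:

$$\int a\cdot\Xi\,d\nu\to0,\qquad\text{where }\Xi=\chi(W)\varphi(t,X).\tag{11}$$

From now on constants may depend on $\chi$ and $\varphi$.

### 3.2. Boxes

A *box* of side $r\le1$ is a product $R=I\times q$ of a half-open interval of length $r^2$ and a half-open cube of $\mathbb T^3$ of side $r$. Define

$$\widehat R=\{(t,z)\in\Omega:(t,X(t,z))\in R\},\qquad \nu(R)=\nu(\widehat R).$$

Let $a_R$ be the $\nu$-average of $a$ on $\widehat R$, or zero if $\nu(R)=0$.

Let $s_k=2^{-k}$, and choose $k_0$ so that $s_*:=s_{k_0}\in(\frac12\varepsilon^{5/6},\varepsilon^{5/6}]$. Put $M_0=1/s_*$ and $M_1=\varepsilon^{-11/12}$. Define

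$$\Theta_R=\frac{\nu(R)}{r^3}\le\frac{|\mu|}r,\qquad\Theta_R^*=\max\Big\{M_0,\sup_{R'\supset R}\Theta_{R'}\Big\},\qquad\alpha_R=\min(1,|a_R|).$$

The supremum runs over all boxes containing $R$.

We use a random grid, as in [14]. Let $\omega$ be uniform in $[0,1)^4$. In this section $\mathbb E$ denotes expectation in $\omega$. For $k\ge k_0$, let $\mathscr D_k$ be the partition of $\mathbb R\times\mathbb T^3$ into boxes of side $s_k$ with vertices in $\omega+s_k^2\mathbb Z\times s_k\mathbb Z^3$.

The sets $\widehat Q$, $Q\in\mathscr D_k$, generate a filtration $\mathcal F_k$ on $\Omega$. Write $a_k,\Theta_k,\Theta_k^*,\alpha_k$ for the functions equal to $a_Q,\Theta_Q,\Theta^*_Q,\alpha_Q$ on $\widehat Q$. Then $(a_k)$ is a martingale, and $\Theta_k^*$ is nondecreasing in $k$.

For $Q=I\times q\in\mathscr D_k$, let $Z_Q=\{z:X(I,z)\subset q\}$ if $I\subset(0,T)$, and $Z_Q=\emptyset$ otherwise. Let $L_k$ be the complement in $\Omega$ of the union of the sets $I\times Z_Q$. Then

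$$\widehat Q\setminus L_k=I\times Z_Q,\qquad\mu(Z_Q)\le s_k\Theta_Q.\tag{12}$$

A given path crosses a face of the spatial grid during $I$ with probability at most $3s_k^{-1}\int_I|V|$. The intervals not contained in $(0,T)$ contribute at most $2s_k^2|\mu|$ to $\nu(L_k)$. Hence $\mathbb E\nu(L_k)\le Cs_k\varepsilon^{-1/2}$, and

$$\mathcal L:=\sum_{k\ge k_0}\nu(L_k)^{1/2}\quad\text{satisfies}\quad\mathbb E\mathcal L\le C\varepsilon^{1/6}.\tag{13}$$

For $w\in L^2H^1$, extended by zero in time, put

$$\beta_Q(w)^2=s_k^{-2}\int_I\ \inf_{l\text{ affine}}\|w(t)-l\|^2_{L^2(3q)}\,dt.$$

We use Dorronsoro's inequality [15]:

$$\sum_{k\ge k_0}\sum_{Q\in\mathscr D_k}\beta_Q(w)^2\le C\|\nabla w\|^2_{L^2L^2}.\tag{14}$$

To check it, split $w(t)$ at frequency $1/s_k$. Level $k$ then contributes at most $C\sum_\xi\min(s_k^{-2},s_k^2|\xi|^4)|\hat w(t,\xi)|^2$, and one sums over $k$.

### 3.3. A square-function estimate for the force

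The next lemma was suggested by the refined Sobolev inequalities for $BV$ functions in [16].

**Lemma 5.** *The quantity $\displaystyle\mathcal S=\sum_{k\ge k_0}\int\alpha_k^2\,\frac{\Theta_k}{\Theta_k^*}\,d\nu$ satisfies $\mathbb E\mathcal S\le C$.*

*Proof.* Put $x_Q=\alpha_Q\nu(Q)$. Then $\mathcal S=\sum_kS_k$, where

$$S_k=\sum_{Q\in\mathscr D_k}\frac{x_Q^2}{s_k^3\Theta_Q^*}\le|\nu|.$$

Let $m\ge4$ be an integer, to be fixed below, and let $\gamma=2^{-m}$. For $Q=I\times q\in\mathscr D_k$ and $s=s_k$, define

$$d_Q^2=\sum_{i\ge k}2^{k-i}\int_{\widehat Q}|a_{i+1}-a_i|^2d\nu,\qquad r_Q=\min\Big\{\nu(Q),\ \nu(\widehat Q\cap L_k)+\int_Q|G|\Big\},$$

$$e_Q=\nu(Q)^{1/2}d_Q+s^{3/2}\beta_Q(u)+r_Q .$$

Call $Q'\in\mathscr D_{k+m}$ *central* in $Q$ if it lies in the middle half of $Q$ in each of the four coordinates.

*Step 1. For central $Q'$, with $C_0$ independent of $m$,*

$$\alpha_Q\nu(Q')\le C_0\gamma^4x_Q+C_me_Q.\tag{15}$$

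We may assume $a_Q\neq0$. We may also assume $I\subset(0,T)$, since otherwise $r_Q=\nu(Q)$.

Let $e=a_Q/|a_Q|$. Let $0\le\zeta\le1$ be a standard smooth cutoff, equal to $1$ on $Q'=I'\times q'$ and supported in $3I'\times3q'$. Write $\langle\cdot\rangle_y$ for the average over the disc $\{y\perp e,\ |y|\le s/8\}$. Set

$$\zeta_y(t,x)=\int_0^1\zeta(t,x-\theta y)\,d\theta,\qquad\psi=\big\langle(y\cdot\nabla\zeta_y)e-(e\cdot\nabla\zeta_y)y\big\rangle_y .$$

The field $\psi$ is divergence-free and supported inside $Q$, with $|\partial_t^i\nabla^l\psi|\le C_ms^{-2i-l}$ for $i,l\le2$. Because $\langle y\rangle_y=0$, it is orthogonal at each time to all affine fields. Moreover

$$e\cdot\psi=\zeta-\bar\zeta,\qquad \bar\zeta=\langle\zeta(t,x-y)\rangle_y\le C\gamma^2\mathbf 1_{3I'\times q}.$$

By (12),

$$\int\bar\zeta(t,X)\,d\nu\le C_0\gamma^4\nu(Q)+C_0\nu(\widehat Q\cap L_k).$$

Since $\zeta\ge\mathbf 1_{Q'}$ and $\alpha_Q\le\min(1,|a_Q|)$, it follows that

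$$\alpha_Q\nu(Q')\le C_0\gamma^4x_Q+C_0\nu(\widehat Q\cap L_k)+\Big|\int a_Q\cdot\psi(t,X)\,d\nu\Big|.$$

On a box of level $i\ge k$, the oscillation of $\psi$ is at most $C_m2^{k-i}$. Expanding in martingale differences gives

$$\Big|\int(a-a_Q)\cdot\psi\,d\nu\Big|\le C_m\sum_{i\ge k}2^{k-i}\int_{\widehat Q}|a_{i+1}-a_i|\,d\nu\le C_m\nu(Q)^{1/2}d_Q .$$

Now test (10) with $\psi$. The pressure drops out, and we may subtract an affine field from $u(t)$ at each time. Thus

$$\Big|\int a\cdot\psi\,d\nu\Big|=\Big|\iint u\cdot(\partial_t\psi+\Delta\psi)+G\cdot\psi\Big|\le C_m\Big(s^{3/2}\beta_Q(u)+\int_Q|G|\Big).$$

These bounds prove (15). The minimum in $r_Q$ is allowed because the left side of (15) is at most $\nu(Q)$.

*Step 2. Contraction.* Summing over all $Q'\in\mathscr D_{k+m}$ inside $Q$, we have $\sum|\alpha_{Q'}-\alpha_Q|\nu(Q')\le C_me_Q$. Hence $\sum x_{Q'}\le x_Q+C_me_Q$. For central $Q'$, (15) also gives $x_{Q'}\le C_0\gamma^4x_Q+C_me_Q$. Therefore

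$$\sum_{Q'\text{ central}}x_{Q'}^2\le2C_0\gamma^4x_Q^2+C_me_Q^2 .$$

Divide by $\gamma^3s^3\Theta_Q^*$ and use $\Theta_{Q'}^*\ge\Theta_Q^*$.

The term of $S_{k+m}$ indexed by $Q'$ depends only on the set $Q'$. Conditionally on $\mathscr D_{k+m}$, each $Q'$ is central in its ancestor of level $k$ with probability $1/16$. So

$$\mathbb ES_{k+m}\le32C_0\gamma\,\mathbb ES_k+C_m\,\mathbb E\sum_{Q\in\mathscr D_k}\Big(d_Q^2+\beta_Q(u)^2+r_Q\frac{\Theta_Q}{\Theta_Q^*}\Big).$$

Fix $m$ so that $32C_0\gamma\le\frac12$. Since $S_k\le|\nu|$, it remains to show that the last term has bounded sum over $k$.

*Step 3. The errors.* By orthogonality, $\sum_Qd_Q^2\le2\|a\|^2$. The terms $\beta_Q(u)^2$ and $\nu(\widehat Q\cap L_k)$ are handled by (14) and (13).

The boxes of level $k$ with $\Theta_Q\le s_k/s_*^2$ contribute at most $|\nu|s_k/s_*$ to $\sum r_Q\Theta_Q/\Theta_Q^*$, and this is summable. Each remaining box has volume $s_k^5\le s_ks_*^2\nu(Q)$. By (10) and Hölder's inequality, the integral of $|G|$ over their union is at most $C\varepsilon^{-1/2}(s_ks_*^2)^{1/5}$. The sum over $k\ge k_0$ is at most $C\varepsilon^{-1/2}s_*^{3/5}\le C$. ∎

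### 3.4. Particles with different velocities rarely meet

Fix $\eta\in(0,\frac12)$. Use a tilde for quantities attached to a second particle $\tilde z$, and put

$$\Lambda(t,z)=\sup_{0<s\le1/8}\frac1s\,\mu\big\{\tilde z:\ \operatorname{dist}(X,\tilde X)(t)\le2s,\ |W-\tilde W|(t)\ge\eta\big\}.$$

**Lemma 6.** *For all $K>0$, $\ \nu\{\Lambda>K\}\le C/(\eta^2K)$.*

*Proof.* For each pair $(z,\tilde z)$, cut $[0,T]$ at the times when

$$\int_0^t\big(1+|\dot X|+|\dot{\tilde X}|+|\dot W|+|\dot{\tilde W}|\big)$$

is a multiple of $\eta/4$. In each resulting closed interval $J$, let $t_J$ be the first minimiser of $\operatorname{dist}(X,\tilde X)$. Define a measure on $\mathbb R$ by $\pi_z=\int\sum_J\delta_{t_J}\,d\mu(\tilde z)$. By (9),

$$\int|\pi_z|\,d\mu(z)\le C\varepsilon^{-1/2}/\eta.$$

Suppose that, at a time $t\in J$, $\operatorname{dist}(X,\tilde X)\le2s$ and $|W-\tilde W|\ge\eta$. Lift $Y=X-\tilde X$ so that $|Y(t)|\le2s$. On $J$ we have $|Y|\le\frac12$, so $|Y|$ equals the distance on the torus. Hence $|Y(t_J)|\le2s$. Since $W-\tilde W$ varies by at most $\eta/4$ on $J$,

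$$4s\ge|Y(t)-Y(t_J)|\ge\tfrac34\eta\varepsilon^{-1/2}|t-t_J| .$$

So the measure in the definition of $\Lambda$ is at most $\pi_z\{t':|t'-t|\le6s\varepsilon^{1/2}/\eta\}$. It follows that $\Lambda(\cdot,z)$ is at most $12\varepsilon^{1/2}/\eta$ times the maximal function of $\pi_z$. Apply the weak $(1,1)$ inequality in time and integrate in $z$. ∎

### 3.5. The cutoff of the fast region

Let $h=\chi(\varepsilon^{1/2}u)\varphi$. Let $h_k$ be its convolution in $x$ with an even smooth mollifier of radius $s_k$, and let $H_k=h_k(t,X)$. All these functions are uniformly bounded, and

$$\|h\|_{L^2H^1}\le C\varepsilon^{1/2}.\tag{16}$$

**Lemma 7.** *For $0<\tau\le1$,*

$$\|h(\cdot+\tau)-h\|^2_{L^2(\mathbb R\times\mathbb T^3)}\le C\tau\log(2/\tau).\tag{17}$$

*Moreover, there is an integer $N\in(k_0,C/\varepsilon]$ such that $\|H_{k_0}\|+\|\Xi-H_N\|\to0$.*

*Proof.* Let $K_t$ be the kernel of $\mathbb Pe^{t\Delta}$, with $K_t=0$ for $t<0$. The entries of $\partial_tK_t$ are sums of second derivatives of the heat kernel. Hence $\|\partial_tK_t\|_1\le C/t$ and $\|K_t\|_1\le C(1+|\log t|)$. Consequently

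$$\int_{-\infty}^T\|K_{t+\tau}-K_t\|_1\,dt\le C\tau\log(2/\tau).$$

The source in (10) has $L^1$ norm $O(\varepsilon^{-1/2})$, and $u_0$ is bounded in $L^1$. Duhamel's formula gives

$$\|u(\cdot+\tau)-u\|_{L^1((0,T-\tau)\times\mathbb T^3)}\le C\varepsilon^{-1/2}\tau\log(2/\tau).$$

Since $\chi$ is Lipschitz, $\varphi$ is smooth with compact support, and $h$ is bounded, this implies (17).

Next, $\|h_{k_0}(t)\|_\infty\le Cs_*^{-1/2}\|h(t)\|_{6}$, so $\|H_{k_0}\|\le C\varepsilon^{1/12}$ by (16). Also $\|\Xi-h(t,X)\|\le C\varepsilon^{1/2}\|a\|$.

Finally, (H) and the usual moment interpolation give

$$\|\rho\|_{5/3}\le C\|f\|_\infty^{2/5}\Big(\iint|v|^2f\Big)^{3/5}\le e^{C/\varepsilon}.$$

The image of $\nu$ under $(t,X)$ has density at most $\rho/\varepsilon$. Therefore

$$\|h(t,X)-H_N\|^2\le e^{C/\varepsilon}\|h-h_N\|_{L^5_{t,x}}^2\le e^{C/\varepsilon}s_N^{4/5}.$$

Take for $N$ the integer part of a large multiple of $1/\varepsilon$. ∎

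### 3.6. The stopping time

Let $\sigma$ be the first $k\in[k_0,N)$ at which one of the following holds:

- (i) $\Theta_k\ge M_0$ and $|a_k|\le\eta$;
- (ii) $\Theta_k^*>M_1$ or $|a_k|>1/\eta$.

Put $\sigma=\infty$ if there is no such $k$. Let $\Omega_0=\{\sigma=\infty\}$, let $\Omega_1$ be the set where (i) holds at level $\sigma$, and let $\Omega_2$ be the rest of $\Omega$.

**Lemma 8.** *$\limsup_{\varepsilon\to0}\mathbb E\nu(\Omega_2)\le C\eta^2$.*

*Proof.* Doob's inequality gives $\nu\{\sup_k|a_k|>1/\eta\}\le C\eta^2$. It remains to treat $\Omega_2'=\{\sigma<\infty,\ \Theta^*_\sigma>M_1\}$.

Fix a large constant $\ell\ge2+|\mu|$, and put $\lambda=8\ell^3$ and $K_i=\lambda^iM_0$. Let $i_*$ be the largest $i$ with $K_i\le M_1$. Then $i_*\to\infty$ as $\varepsilon\to0$.

Fix a point $P\in\Omega$ that lies in $\widehat R$ for some box with $\Theta_R>M_1$. No other point can belong to $\Omega_2'$. For $1\le i\le i_*$, consider the boxes $R$ with $P\in\widehat R$ and $\Theta_R>K_i$. Choose one, $R_i$, whose side $r_i$ exceeds half the supremum of their sides. This choice does not involve the grid.

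Define $k_i$ by $\ell r_i\le s_{k_i}<2\ell r_i$. Since $r_i\le|\mu|/K_i$, we have $k_i\ge k_0$. The choice of $r_i$ gives $\Theta^*_{k_i}(P)\le K_i$.

With probability at least $1-4/\ell$, the box $R_i$ lies in a single box of $\mathscr D_{k_i}$. In that case, at the point $P$,

$$K_{i-1}<\Theta_{k_i}\le\Theta_{k_i}^*\le K_i.\tag{18}$$

By Markov's inequality, with probability at least $1-8/\ell$, (18) holds for at least $i_*/2$ indices. By (18), the corresponding levels $k_i$ are distinct.

Suppose in addition that $P\in\Omega_2'$. These levels are then smaller than $\sigma$, because $\Theta^*_k$ is nondecreasing. So (i) fails at each of them, which forces $\alpha_{k_i}>\eta$. The integrand $\sum_k\alpha_k^2\Theta_k/\Theta_k^*$ at $P$ is then at least $i_*\eta^2/(2\lambda)$. By Fubini,

$$\mathbb E\nu(\Omega_2')\le\frac{8|\nu|}\ell+\frac{2\lambda\,\mathbb E\mathcal S}{i_*\eta^2}.$$

Use Lemma 5, let $\varepsilon\to0$, and then let $\ell\to\infty$. ∎

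### 3.7. Proof of (11)

Put $\bar a=a_\sigma$ on $\{\sigma<\infty\}$ and $\bar a=a$ on $\Omega_0$. Then $\|\bar a\|\le\|a\|$, and the conditional expectation of $\bar a$ on $\mathcal F_k$ is $\bar a_k=a_{\sigma\wedge k}$. Write

$$\int a\cdot\Xi\,d\nu=\int(a-\bar a)\cdot\Xi\,d\nu+\int\bar a\cdot(\Xi-H_{\sigma\wedge N})\,d\nu+\int\bar a\cdot H_{\sigma\wedge N}\,d\nu=:T_1+T_2+T_3 .$$

The left side depends neither on the grid nor on $\eta$. So it suffices to show that $\limsup\mathbb E|T_i|\le C\eta^{1/2}$ for each $i$, with $C$ independent of $\eta$.

**The term $T_2$.** Splitting over $\Omega_0,\Omega_1,\Omega_2$ gives

$$|T_2|\le C\big(\|\Xi-H_N\|+\eta+\nu(\Omega_2)^{1/2}\big).$$

Lemmas 7 and 8 give the required bound.

**The term $T_1$.** The integrand vanishes on $\Omega_0$, and $\Omega_2$ contributes at most $C\nu(\Omega_2)^{1/2}$. The set $\Omega_1$ is a disjoint union of sets $\widehat Q$ with $\Theta_Q\ge M_0$, on each of which $a-\bar a$ has mean zero. For any uniformly bounded constants $c_Q$, its contribution is therefore at most

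$$C\Big(\sum_Q\int_{\widehat Q}|\Xi-c_Q|\,d\nu\Big)^{1/2}.\tag{19}$$

Discard the boxes $Q\in\mathscr D_k$ with $\nu(\widehat Q\cap L_k)>\nu(Q)/2$, taking $c_Q=0$ for them. Discard also the parts $\widehat Q\cap L_k$ of the other boxes. The total measure discarded is at most $C\mathcal L$.

For a remaining box, $\mu(Z_Q)\ge M_0s_k/2$. Let $\Xi_Q(t)$ be the $\mu$-average of $\Xi(t,\cdot)$ over $Z_Q$, and let $c_Q$ be its average over $I$. On $I\times Z_Q$, the definition of $\Lambda$ gives

$$|\Xi-\Xi_Q|\le C\big(s_*+\eta+\min(1,\Lambda/M_0)\big).$$

The integral of the last term over $\Omega$ tends to zero by Lemma 6. Since the sets $I\times Z_Q$ are disjoint, (9) also gives

$$\sum_Q\int_{I\times Z_Q}|\Xi_Q-c_Q|\,d\nu\le s_*^2\int|\dot\Xi|\,d\nu\le Cs_*^2\varepsilon^{-1/2}\to0 .$$

So (19) is at most $C(\eta+\mathcal L+o(1))^{1/2}$. By (13), this suffices.

**The term $T_3$.** We show that $\mathbb E|T_3|\to0$. Put $g_k=h_{k+1}-h_k$ and $Y_k=\mathbf 1_{\sigma>k}\,g_k(t,X)$. Then

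$$H_{\sigma\wedge N}=H_{k_0}+\sum_{k=k_0}^{N-1}Y_k,$$

and $H_{k_0}$ is negligible by Lemma 7.

For $k<N$, the set $\{\sigma>k\}$ is a union of sets $\widehat Q$, with $Q$ in a family $\mathscr T_k\subset\mathscr D_k$. These boxes satisfy $\Theta_Q^*\le M_1$ and $|a_Q|\le\alpha_Q/\eta$.

Let $Y_k^\circ=Y_k\mathbf 1_{\Omega\setminus L_k}$, so that $\sum_k\|Y_k-Y_k^\circ\|\le C\mathcal L$. The mollifier preserves affine functions, so

$$\sup_q|g_k(t)|\le Cs_k^{-3/2}\inf_{l\text{ affine}}\|h(t)-l\|_{L^2(3q)}.$$

By (12), (14) and (16),

$$\int_{\widehat Q}|Y_k^\circ|^2d\nu\le C\Theta_Q\beta_Q(h)^2\quad(Q\in\mathscr T_k),\qquad\sum_k\|Y_k^\circ\|^2\le CM_1\varepsilon=C\varepsilon^{1/12}.\tag{20}$$

Next we show that $Y_k$ is almost $\mathcal F_{k+n}$-measurable, where $n=\lceil3\log_2(1/\varepsilon)\rceil$. Let $\tilde g_k$ be the Lebesgue average of $g_k$ on each box of $\mathscr D_{k+n}$. The function $\tilde Y_k=\mathbf 1_{\sigma>k}\,\tilde g_k(t,X)$ is bounded and $\mathcal F_{k+n}$-measurable.

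With sums taken over the spatial cubes $q$ of level $k$, we have

$$\sum_qs_k^3\sup_q|\nabla g_k(t)|^2\le C\|\nabla h(t)\|_2^2,\qquad\sum_qs_k^3\sup_q|g_k(t)-g_k(t')|^2\le C\|h(t)-h(t')\|_2^2 .$$

Use these for spatial increments of size $2^{-n}s_k$ and time increments $|t-t'|\le4^{-n}s_k^2$. Together with (12) and (17), they give

$$\|(Y_k-\tilde Y_k)\mathbf 1_{\Omega\setminus L_k}\|^2\le M_1\sum_qs_k\int\sup_q|g_k-\tilde g_k|^2dt\le CM_14^{-n}(k+n)\le C\varepsilon^4 .$$

As $N\le C/\varepsilon$, it follows that $\sum_k\|Y_k-\tilde Y_k\|\le C(\varepsilon+\mathcal L)$.

Since $\int\bar a\cdot\tilde Y_k\,d\nu=\int\bar a_{k+n}\cdot\tilde Y_k\,d\nu$, we obtain

$$\sum_k\int\bar a\cdot Y_k\,d\nu=\sum_k\int(\bar a_{k+n}-\bar a_k)\cdot Y_k^\circ\,d\nu+\sum_k\int\bar a_k\cdot Y_k^\circ\,d\nu+O(\varepsilon+\mathcal L).$$

Orthogonality gives $\sum_k\|\bar a_{k+n}-\bar a_k\|^2\le n\|a\|^2$. By (20), the first sum on the right is $O(n^{1/2}\varepsilon^{1/24})$. Again by (20), the second is at most

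$$\frac C\eta\sum_k\sum_{Q\in\mathscr T_k}\alpha_Q\big(\nu(Q)\Theta_Q\big)^{1/2}\beta_Q(h)\le\frac C\eta(M_1\mathcal S)^{1/2}\varepsilon^{1/2}=\frac C\eta\,\varepsilon^{1/24}\mathcal S^{1/2}.$$

By Lemma 5 and (13), $\mathbb E|T_3|\to0$. This proves (11), and with it Proposition 4. ∎

## 4. Proof of Theorem 1

### 4.1. Passage to the limit

We keep the assumptions (8), and assume also that $B^\varepsilon=\int_0^tb^\varepsilon$ converges to some $B$ in $C([0,T];C^1)$. For Theorem 1, $B^\varepsilon=0$. The compactness argument is modelled on the one for (2) in [17].

The moments of $f^\flat$ satisfy

$$\partial_t\rho^\flat+\operatorname{div}j^\flat=0,\qquad\partial_tj^\flat+\operatorname{div}\Pi^\flat=\varepsilon^{-1}(\rho^\flat u^\varepsilon-j^\flat)+\rho^\flat b^\varepsilon.\tag{21}$$

We know that $\rho^\flat\le C$ and $\int_0^T\!\iint|v-u^\varepsilon|^2f^\flat\le C\varepsilon/\kappa_\varepsilon\le C$. Hence $j^\flat$ is bounded in $L^2_{t,x}$, $\Pi^\flat$ is bounded in $L^1_{t,x}$, and

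$$\kappa_\varepsilon\|j^\flat-\rho^\flat u^\varepsilon\|_{L^2_{t,x}}+\kappa_\varepsilon\|\Pi^\flat-\rho^\flat u^\varepsilon\otimes u^\varepsilon\|_{L^1_{t,x}}\le C\varepsilon^{1/2}.\tag{22}$$

The energy also bounds $\kappa_\varepsilon j^\flat$ in $L^\infty L^2$ and $\kappa_\varepsilon\Pi^\flat$ in $L^\infty L^1$.

Along a subsequence, $u^\varepsilon\rightharpoonup u$ in $L^2H^1$, and $\rho^\flat\to\rho$ in $C([0,T];H^{-1})$ with $\rho$ bounded. Thus $\rho^\flat u^\varepsilon\rightharpoonup\rho u$ in $L^2_{t,x}$. Multiplying the second equation of (21) by $\varepsilon$ shows that $j^\flat\rightharpoonup\rho u$ as well. This proves the continuity equation with datum $\rho_0$.

Since $\|\rho^\sharp\|_1\le C\varepsilon$, we also have $\rho^\varepsilon\to\rho$ in $C([0,T];H^{-2})$, and weakly in $L^1$ at each time.

Now put $P^\varepsilon=\mathbb P(u^\varepsilon+\kappa_\varepsilon j^\flat-\kappa_\varepsilon\rho^\flat B^\varepsilon)$. In its equation the force $F^\flat$ cancels:

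$$\partial_tP^\varepsilon=\mathbb P\big[\Delta u^\varepsilon-\operatorname{div}(u^\varepsilon\otimes u^\varepsilon+\kappa_\varepsilon\Pi^\flat)+F^\sharp+\kappa_\varepsilon B^\varepsilon\operatorname{div}j^\flat\big].\tag{23}$$

So $P^\varepsilon$ is bounded in $L^\infty L^2$ and $\partial_tP^\varepsilon$ is bounded in $L^2H^{-3}$. Hence $P^\varepsilon$ is relatively compact in $C([0,T];H^{-1})$. Using (22) and the strong convergence of $\rho^\flat B^\varepsilon$ in that space, we get

$$\mathbb P[(1+\kappa_\varepsilon\rho^\flat)u^\varepsilon]\to\mathbb P[(1+\kappa\rho)u]\quad\text{in }L^2H^{-1}.$$

Pairing with $u^\varepsilon$ gives $\iint(1+\kappa_\varepsilon\rho^\flat)|u^\varepsilon|^2\to\iint(1+\kappa\rho)|u|^2$. Expanding the square, we conclude that

$$\int_0^T\!\!\int(1+\kappa_\varepsilon\rho^\flat)|u^\varepsilon-u|^2\to0 .$$

This is the strong convergence of $u^\varepsilon$. By (22) and Proposition 4, we can pass to the limit in (23):

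$$\partial_t[(1+\kappa\rho)u-\kappa\rho B]+\operatorname{div}[(1+\kappa\rho)u\otimes u]-\Delta u+\nabla p=\kappa B\operatorname{div}(\rho u).\tag{24}$$

The initial momentum, tested against divergence-free fields, is $\lim P^\varepsilon(0)=\mathbb P[(1+\kappa\rho_0)u_{\rm in}]$. For $B=0$, (24) is (2).

If $\kappa>0$, then $\int_0^T\!\iint|v-u|^2f^\flat\to0$, which gives $f^\varepsilon\to\rho\,\delta_{v=u}$.

For Theorem 1, a diagonal argument covers all $T$, with $\rho\le e^3A$. Along a further subsequence, for almost every $t$,

$$\frac12\int|u^\varepsilon|^2+\frac{\kappa_\varepsilon}2\int\operatorname{tr}\Pi^\flat\to\frac12\int(1+\kappa\rho)|u|^2.$$

The energy inequality and lower semicontinuity now give (3).

### 4.2. The initial layer

Let the data be independent of $\varepsilon$. If $\kappa=0$, then $u_{\rm in}=u_0$ and (3) is already the desired inequality. Let $\kappa>0$. We show that friction removes the excess energy during a time of order $\varepsilon$.

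Fix $L>0$. For $\theta\in[0,L]$, let $X_\varepsilon,V_\varepsilon,U_\varepsilon$ denote $X,V,u^\varepsilon$ at time $\varepsilon\theta$, and put $A_\varepsilon=V_\varepsilon-U_\varepsilon(X_\varepsilon)$. The friction dissipation on $[0,L\varepsilon]$ equals

$$\kappa_\varepsilon\int_0^L\|A_\varepsilon\|^2_{L^2(f_0)}\,d\theta\le C.$$

For smooth divergence-free $\varphi(x)$, we have

$$\partial_\theta V_\varepsilon=-A_\varepsilon,\qquad\frac d{d\theta}\int U_\varepsilon\cdot\varphi=\kappa_\varepsilon\int A_\varepsilon\cdot\varphi(X_\varepsilon)f_0\,dz+O(\varepsilon).$$

Also $\|X_\varepsilon-x\|_{L^2(f_0)}\le CL\varepsilon$. By (4) and the bound on $\rho^\flat$,

$$\int_0^L\!\!\int|U_\varepsilon(X_\varepsilon)-U_\varepsilon(x)|f_0^\flat\,dz\,d\theta\le C_L\varepsilon^{1/2}.$$

Since $f^\sharp_0$ has mass $O(\varepsilon)$, the difference $U_\varepsilon(X_\varepsilon)-U_\varepsilon(x)$ tends to zero in measure for $f_0\,dz\,d\theta$. It is bounded in $L^2(f_0\,dz\,d\theta)$, so it tends to zero weakly there.

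Let $\mathcal H=L^2(\kappa f_0;\mathbb R^3)\times L^2_\sigma$. Define a bounded operator $\mathcal A:\mathcal H\to L^2(\kappa f_0;\mathbb R^3)$ by $\mathcal A(V,U)=V-U(x)$. By the above, any weak limit $S$ of $(V_\varepsilon,U_\varepsilon)$ solves

$$S'=-\mathcal A^*\mathcal AS,\qquad S(0)=(v,u_0),$$

and $A_\varepsilon\rightharpoonup\mathcal AS$. The lower limit of the friction dissipation on $[0,L\varepsilon]$ is therefore at least

$$\int_0^L\|\mathcal AS\|^2d\theta=\tfrac12\|S(0)\|_{\mathcal H}^2-\tfrac12\|S(L)\|_{\mathcal H}^2.$$

Since $\mathcal E^\varepsilon(0)\to\frac12\|S(0)\|_{\mathcal H}^2$, keeping this term in the energy inequality gives (3) with right side $\frac12\|S(L)\|^2_{\mathcal H}$.

By the spectral theorem, $S(L)$ converges as $L\to\infty$ to the orthogonal projection of $S(0)$ onto $\ker\mathcal A=\{(U,U)\}$. By the definition of $u_{\rm in}$, this projection is $(u_{\rm in},u_{\rm in})$. Its squared norm is $\int(1+\kappa\rho_0)|u_{\rm in}|^2$. Theorem 1 is proved. ∎

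## 5. Proof of Theorem 3

*The noise.* We use the corrector of [8], $n_t=\int_0^\infty\mathbb E[m_{t+r}\mid m_t]\,dr$. By the mixing assumption it is bounded in $H^3$, and $m$ is ergodic. The process $M_t=n_t-n_0+\int_0^tm$ is a martingale with stationary, ergodic, square-integrable increments. We take its càdlàg version.

Put $M^\varepsilon_t=\varepsilon^{1/2}M_{t/\varepsilon}$ and $n^\varepsilon_t=n_{t/\varepsilon}$. Then

$$B^\varepsilon=M^\varepsilon-\varepsilon^{1/2}(n^\varepsilon-n_0).$$

The invariance principle for stationary ergodic martingale differences [18, §18] applies to finitely many coordinates of $M^\varepsilon$. Doob's inequality controls the remaining coordinates uniformly in $\varepsilon$. Hence $B^\varepsilon$ converges in law in $C([0,T];H^3)$ to the Wiener process in the statement.

*The energy.* Integration by parts in time gives

$$\int_0^t\langle j,b^\varepsilon\rangle=\int_0^t\langle j,dM^\varepsilon\rangle-\varepsilon^{1/2}\big[\langle j,n^\varepsilon\rangle\big]_0^t+\varepsilon^{1/2}\int_0^t\langle\partial_tj,n^\varepsilon\rangle .$$

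We have $|\langle j,n^\varepsilon\rangle|\le C(1+\mathcal E)$. The analogue of (21) for $f$ gives

$$\varepsilon^{1/2}|\langle\partial_tj,n^\varepsilon\rangle|\le C(1+\mathcal E+\mathcal D^{1/2}).$$

For small $\varepsilon$ and $t\le T$, the energy inequality therefore yields

$$\mathcal E(t)+\int_0^t\mathcal D\le Y_t:=C+C\int_0^t\mathcal E+2\int_0^t\langle j,dM^\varepsilon\rangle .$$

The process $e^{-Ct}Y_t$ is a nonnegative local supermartingale. Hence

$$\operatorname{Prob}\Big(\sup_{[0,T]}\mathcal E+\int_0^T\mathcal D>R\Big)\le C_T/R .$$

*The limit.* Given $\delta>0$, choose $R$ and a compact set $K\subset C([0,T];H^3)$ such that, with probability at least $1-\delta$,

$$\sup_{[0,T]}\mathcal E+\int_0^T\mathcal D\le R\quad\text{and}\quad B^\varepsilon\in K.$$

Let $\mathcal K_\varepsilon$ be the set of triples $(\rho^\varepsilon,u^\varepsilon,B^\varepsilon)$ arising from such samples. By §4.1, any sequence chosen from the sets $\mathcal K_\varepsilon$, with $\varepsilon\to0$, has a convergent subsequence. Its limit solves the continuity equation and (24), with the stated data.

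By a diagonal argument, the set $\mathcal K$ of these limits is compact, and $\sup_{\mathcal K_\varepsilon}\operatorname{dist}(\cdot,\mathcal K)\to0$. Since $\delta$ is arbitrary, the laws are tight. Every limit law gives $\mathcal K$ mass at least $1-\delta$, so it is concentrated on solutions.

The process $B^\varepsilon$ differs by $O(\varepsilon^{1/2})$ from a martingale that is bounded in $L^2$, in a filtration to which $(\rho^\varepsilon,u^\varepsilon)$ is adapted. So $B$ is a martingale in the filtration generated by $(\rho,u,B)$. It has the law of a Wiener process, so by Lévy's theorem it is a Wiener process in that filtration.

Finally, $d(\rho B)=\rho\,dB-B\operatorname{div}(\rho u)\,dt$. This turns (24), with $\kappa=1$, into the stated equation. ∎
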